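\documentclass[11pt]{amsart}
\usepackage{amssymb}
\def\CC{\mathbb C}\def\HH{\mathbb H}\def\RR{\mathbb R}
\def\D{\mathcal D}\def\T{\mathcal T}\def\R{\mathcal R}\def\P{\mathcal P}
\def\g{\mathfrak g}\def\tw{\mathbf t}\def\dd{\partial}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\ax}{ax}
\DeclareMathOperator{\curl}{curl}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}

\begin{document}
\title{A Bochner inequality for convex cores and pleating rays}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An infinitesimal quasiconformal deformation of a Kleinian group changes both the hyperbolic metric and the bending measure on the boundary of the convex core. We prove that the Weil--Petersson symplectic pairing of these two variations is at least the square of the $L^2$-norm of the deformation over the core. The inequality has no error term and its constant is universal. It holds for all finitely generated torsion free groups whose core is three dimensional, allowing cusps, compressible boundary, degenerate ends and arbitrary bending laminations.

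It follows that all these groups are infinitesimally rigid with respect to the bending measure, and with respect to the boundary metric. It also follows that every pleating ray, in particular in the Maskit embedding of any surface, is a real analytic curve on which the complex length of the bending lamination has no critical point, and whose speed is explicitly controlled by the decrease of that length.

\medskip
\noindent{\bf MSC classification:} 30F40, 30F60, 57K32
\end{abstract}
\maketitle

\section{Introduction}

The method of pleating rays locates a space of discrete groups by following the curves on which the projective class of the bending measure is constant. Keen and Series~\cite{KS1} introduced it for the Maskit embedding of the once punctured torus. In~\cite{Se}, Series took the first step in higher dimension by finding the asymptotic directions of rational rays for the twice punctured torus. To follow a ray in from infinity, one needs to know that the equations which define it never become singular. For rational laminations this is a theorem of Choi and Series~\cite{CS}, who also showed that the Jacobian of the lengths with respect to the bending angles is negative definite. Their proof doubles the convex core to make a cone manifold. It is not available for irrational laminations, and it gives no bound which would survive a limit. The purpose of this paper is to prove such a bound.

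Throughout, $G$ is a finitely generated, torsion free, non-elementary Kleinian group with non-empty regular set $\Omega$. Let $C$ be the convex core of $M=\HH^3/G$ and put $\Sigma=\dd C$. Let $\D$ be the Teichm\"uller space of $\Omega/G$, which parameterises the quasiconformal deformations of $G$. Let $\D^*\subset\D$ be the open set of groups whose limit set is not contained in a circle. For a Maskit embedding $\D^*=\D$. The induced metric and the bending measure of the core boundary define maps
$$m:\D^*\to\T(\Sigma),\qquad \beta:\D^*\to ML(\Sigma).$$

Thurston conjectured that each of $m,\beta$ determines the group. For rational bending measures this was proved by Bonahon and Otal~\cite{BO}. Dular and Schlenker~\cite{DS1} proved that $\beta$ is injective for convex cocompact groups, and Dular extended this to geometrically finite groups~\cite{Du2} and to one-sided degenerate surface groups~\cite{Du1}. Injectivity does not exclude critical points. Very recently Dular and Schlenker~\cite{DS2} proved, for convex cocompact groups, that $m$ is injective and that $m$ and $\beta$ have no critical points in $\D^*$.

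A tangent vector $u$ to $\D^*$ gives two tangent vectors to $\T(\Sigma)$. The first is $a(u)=dm(u)$. The second, $b(u)$, is the infinitesimal shear along the variation of $\beta$. The vector $u$ is also a cohomology class with coefficients in the bundle of Killing fields, and we let $\|u\|$ be the least $L^2$-norm over $C$ of a closed form representing it. Let $\varpi$ be the Weil--Petersson symplectic form. Definitions and normalisations are in Section~\ref{sec:bending}. Our main result is:

\begin{introthm}\label{thm:A}
For every tangent vector $u$ to $\D^*$,
$$\varpi\bigl(a(u),b(u)\bigr)\ \geq\ \|u\|^2 .$$
\end{introthm}

For example, for a deformation through cores bent along fixed closed curves, with lengths $l_i$ and bending angles $\theta_i$, this says that $-\sum\dot\theta_i\dot l_i\geq\|u\|^2$. Nothing is assumed about the lengths of the curves or the width of their collars.

The closest earlier estimate is inequality (3) in the introduction of~\cite{DS2}. That estimate is for convex cocompact groups. Its constants depend on the point of $\D^*$, and it contains an error term proportional to $|a(u)|^2$, so that it does not determine the sign of the pairing. Thus Theorem~\ref{thm:A} is new even for quasifuchsian groups of closed surfaces. Its first consequence is the infinitesimal form of both of Thurston's conjectures, in the presence of cusps and degenerate ends.

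\begin{introthm}\label{thm:B}
On $\D^*$, the map $m$ is a local $C^1$-diffeomorphism, and $\beta$ is a local homeomorphism whose tangent map is everywhere injective.
\end{introthm}

Now let $\nu_1,\dots,\nu_k$ be linearly independent transverse measures carried by one compact geodesic lamination, and let $l_i$ be the length of $\nu_i$ in the metric $m$. The \emph{pleating variety} $\P$ consists of the groups in $\D^*$ for which $\beta=\sum\theta_i\nu_i$ with all $\theta_i>0$. If $k=1$ it is a \emph{pleating ray}, and we drop the index.

\begin{introthm}\label{thm:C}
Suppose that $\P$ is non-empty.
\begin{enumerate}
\item[(i)] $\P$ is a totally real, real analytic submanifold of $\D^*$, with analytic local coordinates $\theta_1,\dots,\theta_k$.
\item[(ii)] For $u=\sum x_j\,\dd/\dd\theta_j$ we have $-\sum x_ix_j\,\dd l_i/\dd\theta_j\geq\|u\|^2$. The complex lengths of $\nu_1,\dots,\nu_k$ have independent differentials at every point of $\P$.
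\item[(iii)] An arc $\theta'\leq\theta\leq\theta''$ of a pleating ray has $\|\cdot\|$-length at most
$$\sqrt{(\theta''-\theta')\,\bigl(l(\theta')-l(\theta'')\bigr)}.$$
If, at a point of the ray, a closed geodesic of complex length $L$ has an embedded tube of radius $R$ contained in $C$, then at that point
$$\Bigl|\frac{dL}{d\theta}\Bigr|^2\leq\frac{\Re L}{\pi\log(1+\tanh^2R)}\,\Bigl|\frac{dl}{d\theta}\Bigr| .$$
\end{enumerate}
\end{introthm}

This carries the local parameterisation theorem of Choi and Series over to arbitrary laminations and makes it effective. For convex cocompact groups, part (i) can also be deduced from~\cite{DS2}. We make no new claims about the global injectivity of $m$ or $\beta$.

\medskip
The proof belongs to the Bochner method as developed by Hodgson and Kerckhoff~\cite{HK}, from whom we take the description of the bundle of Killing fields and the boundary term. Kerckhoff and Storm~\cite{KSt} used this method for totally geodesic boundary, and~\cite{DS2} rests on an integration by parts over smooth convex domains. Here we work on the core itself. We normalise a closed form by solving a first order system of Maxwell type. The cost of this normalisation is the boundary term in Gaffney's inequality, which has a favourable sign on any convex domain. We apply this twice. First we treat arbitrary laminations when $b(u)=0$, and deduce that rational groups are dense. Then we treat arbitrary $u$ at a rational group, where the boundary term can be computed exactly.

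Section~\ref{sec:bending} collects background. Section~\ref{sec:estimate} proves the integral estimate, and Section~\ref{sec:extend} restates it in terms of data on $\Sigma$. The two applications are in Sections~\ref{sec:fix} and~\ref{sec:positive}, where Theorems~\ref{thm:A} and~\ref{thm:B} are proved. Theorem~\ref{thm:C} is proved in Section~\ref{sec:rays}. Some pointwise identities are checked in the Appendix.

\section{Bending and deformations}\label{sec:bending}

From now on $G\in\D^*$. We write $\Lambda$ for its limit set and $\tilde C$ for the convex hull of $\Lambda$. Since $\tilde C$ is convex with non-empty interior, $\Sigma$ is locally a Lipschitz graph. We orient it by its outward normal $n$. By Ahlfors' finiteness theorem and~\cite{EM}, $\Sigma$ is a possibly disconnected hyperbolic surface of finite area, bent along a compactly supported measured lamination. The manifolds $\D$, $\T(\Sigma)$ and $ML(\Sigma)$ have the same real dimension $2d$, and $m,\beta$ are continuous~\cite{KS2}.

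\subsection{Killing fields}
Let $\g=\mathfrak{sl}(2,\CC)$. For $x\in\HH^3$, identify $\g$ with $T_x\HH^3\otimes\CC$ by sending a Killing field $K$ to $K(x)+\frac i2\curl K(x)$. Thus a unit vector $e$ is the unit translation in the direction $e$, and $ie$ is the unit rotation about it. This identifies the flat bundle $E=\HH^3\times_G\g$ with $TM\otimes\CC$, and the flat connection becomes
\begin{equation}\label{eq:D}
D_Xs=\nabla_Xs-iX\times s.
\end{equation}
We extend the dot and cross products complex bilinearly. The dot product is $D$-parallel, and is used to form wedge products of $E$-valued forms. Norms are Hermitian. The stabiliser of a plane $\Pi$ through $x$ with normal $n$ has Lie algebra $T_x\Pi\oplus i\RR n$.

An $E$-valued $1$-form is written $\omega=\omega'+i\omega''$, with $\omega',\omega''$ endomorphisms of $TM$. In an orthonormal frame, $|\omega|^2=\sum_j|\omega e_j|^2$.

A tangent vector to $\D$ is given by a continuous vector field $v$ on the sphere with $\bar\dd v$ bounded and $G$-invariant. The derivative of the representation is the cocycle $u(\gamma)=v-\gamma_*v\in\g$. By a theorem of Bers~\cite{Be}, its cohomology class determines the tangent vector, and we denote both by $u$. A $\g$-valued function $s$ \emph{has cocycle $u$} if
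$$s(\gamma x)=\Ad\gamma\,s(x)+u(\gamma).$$
Then $ds$ descends to a closed $E$-valued form, which is said to represent $u$. We define $\|u\|^2=\inf\int_C|ds|^2$, over all locally $H^1$ functions on the interior of $\tilde C$ with cocycle $u$.

\begin{lemma}\label{lem:norm}
The function $\|u\|$ is lower semicontinuous on $T\D^*$, and is positive for $u\neq0$.
\end{lemma}
\begin{proof}
Let $(G_j,u_j)\to(G,u)$, normalised so that the representations and cocycles converge. Let $s_j$ have cocycle $u_j$, and suppose the integrals of $|ds_j|^2$ over the respective cores tend to $I<\infty$. The limit sets converge, and the groups are conjugate to $G$ by bi-Lipschitz maps of $\HH^3$ which tend to the identity with constants tending to $1$, see~\cite{Mc} Appendix B. So for large $j$, a given compact subset of the interior of $\tilde C$ lies in the interior of the hull of $G_j$. It projects to $\HH^3/G_j$ with bounded multiplicity, and injectively if it injects into $M$.

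By the Poincar\'e inequality there are constants $c_j$ such that $s_j-c_j$ is locally bounded in $H^1$. Equivariance under a finite generating set bounds $c_j$, since $G$ fixes no non-zero vector of $\g$. A weak limit $s$ has cocycle $u$. Exhausting an open fundamental domain gives $\int_C|ds|^2\leq I$. This proves semicontinuity, and shows that the infimum is attained. If it is zero, then $s$ is constant and $u$ is a coboundary.
\end{proof}

\subsection{The bending cocycle}\label{sec:cocycle}
The following constructions are made on each component of $\Sigma$. Represent $m\in\T(\Sigma)$ by a Fuchsian group acting on a plane $\HH^2\subset\HH^3$ with normal $n$. Let $\lambda\in ML(\Sigma)$, with lift $\tilde\lambda$. When a path crosses a leaf $\ell$, let $e^\perp$ be the unit normal to $\ell$ in $\HH^2$ in the direction of crossing. Let $e$ be the unit tangent to $\ell$ with $e\times e^\perp=n$, and let $X_\ell\in\mathfrak{sl}(2,\RR)$ be the translation along $e$. For $x\notin\tilde\lambda$ let
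$$B(x)=\prod\exp(-iX_\ell\,d\lambda)$$
be the ordered product integral along the segment from a base point to $x$, see~\cite{EM}. The bent surface is $f(x)=B(x)x$, and its holonomy is
\begin{equation}\label{eq:hol}
\rho(\gamma)=B(\gamma x)\,\gamma\,B(x)^{-1}.
\end{equation}
Let $\R$ be the product, over the components of $\Sigma$, of the character varieties with parabolic peripheral elements, and let $\Phi(m,\lambda)\in\R$ be the class of $\rho$. Restriction to the boundary gives a holomorphic map $r:\D\to\R$, and $r=\Phi\circ(m,\beta)$ on $\D^*$. The restricted representations are non-elementary, so near them $\R$ is a complex manifold of dimension $2d$.

We use two results of Bonahon, valid for surfaces of finite type.

\smallskip
(B1) \cite{Bon1}. For a maximal geodesic lamination $\mu$, the shear-bend cocycle gives local holomorphic coordinates on the open set of representations realising $\mu$. If $\lambda$ is carried by $\mu$, then with suitable signs $\Phi(m,\lambda)$ has coordinate $\sigma(m)+i\lambda$, where the shear cocycle $\sigma$ is a real analytic coordinate system on $\T(\Sigma)$. The complex length of a measure $\nu$ carried by $\mu$ is a linear function of these coordinates, equal to $l_\nu(m)$ at $\Phi(m,\lambda)$.

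\smallskip
In particular $\dd\Phi/\dd m$ extends to a complex linear isomorphism
$$J:T_m\T(\Sigma)\otimes\CC\to T_{\Phi(m,\lambda)}\R .$$

(B2) \cite{Bon2}. The map $\Phi$ is a local homeomorphism, and both it and its local inverse are tangentiable, that is, have one-sided directional derivatives which are attained locally uniformly in the direction. The tangent map is
$$(\dot m,\dot\lambda)\mapsto J\bigl(\dot m+i\tw(\dot\lambda)\bigr),$$
where $\tw(\dot\lambda)\in T_m\T(\Sigma)$ is the infinitesimal shear along the transverse cocycle $\dot\lambda$.

\smallskip
We define the real vectors $a(u),b(u)$ by
\begin{equation}\label{eq:ab}
dr(u)=J\bigl(a(u)+ib(u)\bigr).
\end{equation}
By (B2), $a$ is the tangent map of $m$, and $b(u)=\tw(T\beta(u))$.

\begin{lemma}\label{lem:J}
The map $J$ depends continuously on $(m,\lambda)$. Hence $a$ and $b$ are continuous on $T\D^*$.
\end{lemma}
\begin{proof}
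As the Fuchsian group moves into quasifuchsian space, the endpoints of the leaves, and hence the $X_\ell$, move holomorphically. So the product integral extends $\Phi(\cdot,\lambda)$ holomorphically, with bounds which are locally uniform in $\lambda$. If $\lambda_j\to\lambda$, these extensions converge on Fuchsian space by continuity of $\Phi$. By Montel's theorem and the identity theorem they converge locally uniformly nearby, and so do their derivatives.
\end{proof}

\subsection{The symplectic form}\label{sec:form}
By the Eichler--Shimura isomorphism, each $a\in T_m\T(\Sigma)$ is represented by a unique closed form $A_a$ which is the real part of an integrable holomorphic quadratic differential, regarded as a symmetric traceless endomorphism of $T\HH^2$. Write $A_a=dy_a$, where $y_a:\HH^2\to\mathfrak{sl}(2,\RR)$ has cocycle $a$. We normalise the Weil--Petersson form by
$$\varpi(a,b)=\int_\Sigma A_a\wedge A_b .$$

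For a simple closed geodesic $\nu$, the vector $\tw(\nu)$ is represented by a locally constant function which jumps by $-X_\ell$ on crossing each lift $\ell$. Hence $\varpi(a,\tw(\nu))=-\int_\nu A_ae\cdot e$. This is Wolpert's duality formula
\begin{equation}\label{eq:dual}
\varpi(a,\tw(\nu))=-dl_\nu(a),
\end{equation}
which extends to all $\nu\in ML(\Sigma)$ by continuity~\cite{Ke}.

\section{An integral estimate on the core}\label{sec:estimate}

For $E$-valued $1$-forms $\omega,\eta$ and an oriented orthonormal frame $e_j$, put
$$\ax\omega=\sum_je_j\times\omega e_j,\qquad
\hat\omega(X,Y)=X\times\omega Y-Y\times\omega X,$$
$$q(\omega,\eta)=\Re\bigl(\tr(\omega\bar\eta)-\tr\omega\,\tr\bar\eta\bigr).$$
Write $Q_N(\omega,\eta)=\int_Nq(\omega,\eta)$ and $Q_N(\omega)=Q_N(\omega,\omega)$. Splitting $\omega$ into symmetric and skew parts gives
\begin{equation}\label{eq:norm}
|\omega|^2=q(\omega,\omega)+|\ax\omega|^2+|\tr\omega|^2 .
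\end{equation}
For a closed form $\omega$ and a section $s=V+iW$, the following identities are proved in the Appendix:
\begin{gather}
\ax Ds=\curl s+2is,\qquad \tr Ds=\dv s,\qquad \dv\ax\omega=2i\tr\omega,\label{eq:ax}\\
q(\omega,\omega)\,\mathrm{vol}=d(\omega'\wedge\omega''),\qquad
q(\omega,Ds)\,\mathrm{vol}=-d\,\Re(\hat\omega\cdot\bar s),\label{eq:stokes}\\
q(Ds,Ds)=\dv\bigl(\nabla_VV-V\dv V+\nabla_WW-W\dv W+2V\times W\bigr).\label{eq:gaff}
\end{gather}

Call $s=V+iW$ \emph{admissible} on a domain $N$ if $V$ is tangent and $W$ is normal to $\dd N$. Suppose that $\dd N$ is smooth and convex, with second fundamental form $\mathrm{II}\geq0$. For smooth, compactly supported admissible $s$, the divergence theorem and~\eqref{eq:gaff} give Gaffney's inequality in the form
\begin{equation}\label{eq:convex}
Q_N(Ds)=-\int_{\dd N}\bigl(\mathrm{II}(V,V)+|W|^2\tr\mathrm{II}\bigr)\leq0 .
\end{equation}

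Let $C^+$ be the $1$-neighbourhood of $C$.

\begin{proposition}\label{prop:main}
Let $\omega\in L^2(C^+)$ be a closed form representing $u$. Write $\ax\omega=F_1+iF_2$ and $\tr\omega=g_1+ig_2$. Suppose that
\begin{enumerate}
\item[(a)] $Q_C(\omega,Ds)=0$ for every admissible $s\in H^1(C)$;
\item[(b)] $\int_C(F_2\cdot\nabla\phi+2g_1\phi)=0$ for every real function $\phi\in H^1(C)$.
\end{enumerate}
Then $\|u\|^2\leq Q_C(\omega)$.
\end{proposition}

\begin{proof}
The function $\sinh d(\cdot,C)$ is strictly convex on $M\setminus C$, so by~\cite{GW} it is a uniform limit there of smooth strictly convex functions. Taking regular sublevel sets, we obtain closed domains $N_j\supset C$ with smooth convex boundary, contained in the $1/j$-neighbourhood of $C$. Note that $\|\omega\|_{L^2(N_j\setminus C)}\to0$.

\smallskip
\emph{Step 1: the system on $N=N_j$.} Let $h\in H^1(N)$ be the real function satisfying
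\begin{equation}\label{eq:h}
\int_N(\nabla h\cdot\nabla\phi+h\phi)=\int_N(F_2\cdot\nabla\phi+2g_1\phi)\quad\text{for all }\phi\in H^1(N).
\end{equation}
Take $\phi=h$. By (b), only $N\setminus C$ contributes on the right, so $\|h\|_{H^1(N)}\to0$ as $j\to\infty$.

Let $\mathcal H$ be the completion of the smooth vector fields with compact support in the interior of $N$, in the norm $\|Z\|_{L^2}+\|\curl Z\|_{L^2}$. By the Riesz theorem there is $W\in\mathcal H$ with
$$\int_N(\curl W\cdot\curl Z+4W\cdot Z)=\int_N\bigl(2F_1\cdot Z-(F_2-\nabla h)\cdot\curl Z\bigr)$$
for all $Z\in\mathcal H$. Put $V=-\frac12(\curl W+F_2-\nabla h)$. Then $V,W$ are bounded in $L^2(N)$ independently of $j$, and
$$\curl V-2W=-F_1,\qquad\curl W+2V=-F_2+\nabla h .$$
By~\eqref{eq:ax} we have $\dv F_1=-2g_2$, so the first equation gives $\dv W=-g_2$. Since $W\in\mathcal H$, its curl is orthogonal to all gradients. Thus~\eqref{eq:h} gives
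$$\int_NV\cdot\nabla\phi=\int_N(g_1-h/2)\phi\quad\text{for all }\phi\in H^1(N).$$
This says that $\dv V=h/2-g_1$, and that $V$ is weakly tangent to $\dd N$. So $s=V+iW$ satisfies
\begin{equation}\label{eq:gauge}
\ax(\omega+Ds)=i\nabla h,\qquad\tr(\omega+Ds)=h/2 .
\end{equation}

\smallskip
\emph{Step 2: the estimate on $N$.} A vector field which is in $L^2$ together with its curl and divergence, and whose normal or tangential part vanishes weakly on a smooth boundary, is locally $H^1$ up to that boundary~\cite{Fr}. So $s$ is locally $H^1$ and admissible. By density, \eqref{eq:convex} holds for $\chi s$ whenever $\chi$ is a compactly supported cutoff function. By~\eqref{eq:norm},
$$\int_N|D(\chi s)|^2\leq\int_N\bigl(|\ax D(\chi s)|^2+|\tr D(\chi s)|^2\bigr).$$
Let $\chi\to1$ with $\sup|d\chi|\to0$. Using~\eqref{eq:gauge}, we find that $s$ is bounded in $H^1(N)$ independently of $j$, and that $Q_N(Ds)\leq0$. Writing now $s_j$ for $s$, equations~\eqref{eq:norm} and~\eqref{eq:gauge} give
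\begin{equation}\label{eq:approx}
\|u\|^2\leq\int_{N_j}|\omega+Ds_j|^2\leq Q_{N_j}(\omega)+2Q_{N_j}(\omega,Ds_j)+o(1).
\end{equation}

\smallskip
\emph{Step 3: the limit.} Pass to a subsequence converging weakly in $H^1(C)$ to $s_\infty$. Admissibility of $s_j=V_j+iW_j$ means that
$$\int_{N_j}\dv(\phi V_j)=\int_{N_j}\dv(Z\times W_j)=0$$
for all smooth compactly supported $\phi,Z$ on $M$. The contributions of $N_j\setminus C$ tend to zero, so $s_\infty$ is admissible on $C$. The right side of~\eqref{eq:approx} tends to $Q_C(\omega)+2Q_C(\omega,Ds_\infty)$, which equals $Q_C(\omega)$ by (a).
\end{proof}

\section{Extending from the boundary}\label{sec:extend}

We now reformulate Proposition~\ref{prop:main} so that it involves only $\Sigma$. Since $C$ may have infinite volume, we first need a square integrable representative of $u$. We use the visual extension of Thurston and Reimann, see~\cite{Mc} Appendix B, and a differential inequality of the kind used by Brock and Bromberg~\cite{BB}.

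Let $v$ be a vector field defining $u$. For $x\in\HH^3$ let $s^*(x)\in\g$ be the orthogonal projection of $v$ to the conformal vector fields, in the $L^2$ inner product of the visual metric from $x$. This is a smooth function with cocycle $u$.

\begin{lemma}\label{lem:visual}
The form $\omega^*=ds^*$ is bounded and lies in $L^2(C^+)$.
\end{lemma}
\begin{proof}
The map $v\mapsto\omega^*(x)$ is complex linear, continuous in the supremum norm, and equivariant under the stabiliser $SO(3)$ of $x$. It vanishes on conformal fields. Modulo these, the visual supremum norm of $v$ is bounded by a multiple of $\|\bar\dd v\|_\infty$. So $\omega^*$ is bounded.

As a complex representation of $SO(3)$, the space of vector fields on the sphere contains no trivial summand. It contains the three dimensional representation just once, as the conformal fields. Hence $\tr\omega^*=0$ and $\ax\omega^*=0$.

Fix $x_0\in C$, and let $I(\varrho)$ be the integral of $|\omega^*|^2$ over the part of $C$ within distance $\varrho$ of $x_0$. For any form, $|\omega'\wedge\omega''|\leq\frac12|\omega|^2$. Since $\Sigma$ has finite area, \eqref{eq:norm}, \eqref{eq:stokes} and Stokes' theorem give a constant $c$ such that $I\leq c+\frac12I'$ almost everywhere. If $I$ ever exceeds $c$, it therefore grows at least like $e^{2\varrho}$.

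On the other hand $\Lambda$ has measure zero, by the tameness theorem~\cite{Ag,CG} and~\cite{Ca}. The sets of directions from a lift of $x_0$ in which a segment of length $\varrho$ stays in $\tilde C$ decrease to $\Lambda$. So balls in $\tilde C$ have volume $o(e^{2\varrho})$, and $I=o(e^{2\varrho})$. Thus $I\leq c$. Finally, $C^+\setminus C$ has finite volume.
\end{proof}

Consider a puncture of $\Sigma$. In upper half space coordinates $(z,t)$, normalise its parabolic to be $\gamma(z)=z+1$. For large $t$, the boundary $\dd\tilde C$ consists of one or two vertical half planes, say $\Im z=0$ and possibly $\Im z=H>0$.

By a \emph{boundary function} for $u$ we mean a continuous, locally $H^1$ function $s^0:\dd\tilde C\to\g$ with cocycle $u$, with the following property. On each such half plane, for large $t$, it is smooth and differs from a constant by a term which, with its derivative, decays exponentially in $t$.

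\begin{proposition}\label{prop:boundary}
Let $s^0$ be a boundary function for $u$, and write $ds^0=\alpha'+i\alpha''$. Suppose that almost everywhere $\alpha'$ takes values in $T\Sigma$, and the $T\Sigma$-component of $\alpha''$ is symmetric and traceless. Then
$$\|u\|^2\leq\int_\Sigma\alpha'\wedge\alpha''.$$
\end{proposition}

\begin{proof}
We first modify $s^*$ in the cusps. In the coordinates above, let $k_0$, and $k_1$ if there is a second half plane, be the limiting constants of $s^0$. Equivariance gives $u(\gamma)=k_j-\Ad\gamma\,k_j$. So $k_1-k_0$ is a multiple of $\dd/\dd z$, and has norm $O(1/t)$.

It also follows that $v-k_0$ is periodic. Under $w=e^{2\pi iz}$ it descends to a vector field with bounded $\bar\dd$-derivative which vanishes at $0$ and $\infty$. Such a field has modulus of continuity $\epsilon\log(1/\epsilon)$, see~\cite{Mc} Appendix A. Therefore $|v-k_0|=O(1+|\Im z|)$. Consequently the visual norm of $v-k_0$, and hence $|s^*-k_0|$, is bounded on
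$$U=\{t>t_0,\ |\Im z|<2t\}.$$
Here $t_0$ is large, and $U/\langle\gamma\rangle$ has finite volume.

Extend $s^0$ to $U$, making it constant in $\Im z$ if there is one half plane, and affine in $\Im z$ if there are two. This extension is $\gamma$-equivariant, has bounded derivative, and differs boundedly from $k_0$. Splice it to $s^*$ using a $\gamma$-invariant cutoff with bounded gradient, supported in $U$ and equal to $1$ on $\{t>2t_0,|\Im z|<t\}$. Doing this equivariantly in each cusp, we obtain a smooth function $s^1$ with cocycle $u$. We have $ds^1\in L^2(C^+)$, and $s^0-s^1$ is a compactly supported $H^1$ section of $E$ over $\Sigma$.

Cover the support of this section by finitely many smooth charts in which $\Sigma$ is a Lipschitz graph over the first two coordinates. In each chart extend the section independently of the third coordinate, and combine these extensions by a partition of unity. The result is a compactly supported section $\zeta\in H^1(M)$. Mollifying in the first two coordinates gives smooth sections which converge to $\zeta$ both in $H^1(M)$ and in $H^1(\Sigma)$.

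Put $\omega=ds^1+D\zeta$. We may apply Stokes' theorem on $C$ to~\eqref{eq:stokes} and to the last identity in~\eqref{eq:ax}, taking $ds^0$ as the pullback of $\omega$ to $\Sigma$. Indeed, this is valid with a compactly supported cutoff for the smooth approximations to $\zeta$, and it passes to the limit. The cutoff can then be removed, because all the forms and sections involved are square integrable. We obtain $Q_C(\omega)=\int_\Sigma\alpha'\wedge\alpha''$.

It remains to check (a) and (b) of Proposition~\ref{prop:main}. Let $e_1,e_2$ be an oriented orthonormal frame of $T\Sigma$. For $s=V+iW$, the boundary integrand for $-Q_C(\omega,Ds)$ is
$$(e_1\times\alpha'e_2-e_2\times\alpha'e_1)\cdot V+(e_1\times\alpha''e_2-e_2\times\alpha''e_1)\cdot W .$$
The first bracket is normal to $\Sigma$. The normal component of the second is $\alpha''e_1\cdot e_1+\alpha''e_2\cdot e_2=0$. This proves (a). Since $\dv F_2=2g_1$, the integral in (b) is $\int_\Sigma\phi\,F_2\cdot n$, and $F_2\cdot n=\alpha''e_1\cdot e_2-\alpha''e_2\cdot e_1=0$.
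\end{proof}

Boundary functions are constructed as follows. Let $m,\lambda$ be the metric and bending measure of $\Sigma$, so that the map $f$ of Section~\ref{sec:cocycle} covers a component of $\dd\tilde C$. For $a\in T_m\T(\Sigma)$ choose a path of Fuchsian representations whose derivative is the cocycle $a$. Let $\dot X^a_\ell$ be the derivative of $X_\ell$ along this path, and put $K_a=\dot BB^{-1}$. The function $K_a$ is locally constant off $\tilde\lambda$.

Now let $a=a(u)$ and $b=b(u)$, and let $y:\HH^2\setminus\tilde\lambda\to\g$ have cocycle $a+ib$. Differentiating~\eqref{eq:hol} shows that
\begin{equation}\label{eq:s0}
s^0=K_a+iK_b+\Ad B\,(y)
\end{equation}
has a cocycle in the class $J(a+ib)=dr(u)$. After adding a constant, this cocycle is the pullback of $u$. Then $s^0-s^*\circ f$ descends to a section of $E$ over our component of $\Sigma$, even if that component is compressible. So $s^0$ defines a function with cocycle $u$ on $\dd\tilde C$, off the bending lines, where
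\begin{equation}\label{eq:ds0}
ds^0=\Ad B\,(dy).
\end{equation}
Our task is to choose $y$ so that $s^0$ has no singular derivative along the bending lines.

\section{Deformations which fix the bending measure}\label{sec:fix}

\begin{proposition}\label{prop:rigid}
If $b(u)=0$ then $u=0$.
\end{proposition}
\begin{proof}
Write $\dot X_\ell$ for $\dot X_\ell^{a}$. We look for a real function $y$ such that
\begin{equation}\label{eq:leaf}
[y(x),X_\ell]=\dot X_\ell\quad\text{whenever }x\in\ell\subset\tilde\lambda .
\end{equation}
Since $X_\ell\cdot X_\ell=1$, we have $\dot X_\ell\in X_\ell^\perp$, and $\ad X_\ell$ is invertible on this subspace. So there is a unique $w(x)\in X_\ell^\perp\subset\mathfrak{sl}(2,\RR)$ such that $y_a+w$ satisfies~\eqref{eq:leaf}. By uniqueness, $w$ descends to a section of the flat bundle over $\lambda$.

The endpoints of the leaf through $x$ are locally Lipschitz functions of $x$. Their velocities are the values of a vector field with bounded $\bar\dd$-derivative, which is H\"older with every exponent less than $1$. Hence $w$ is $\frac34$-H\"older. Whitney's construction extends it to a compactly supported $\frac34$-H\"older section on $\Sigma$, smooth off $\lambda$, with $|Dw|=O(\delta^{-1/4})$, where $\delta$ is the distance to $\lambda$. Put $y=y_a+w$ and define $s^0$ by~\eqref{eq:s0}.

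We claim that $s^0$ is locally $\frac34$-H\"older. Take nearby points $x,x'\notin\tilde\lambda$, and write $B(x')=B(x)P$, where $P$ is the product integral along $[x,x']$. Then
$$\Ad B(x)^{-1}\bigl(s^0(x')-s^0(x)\bigr)=\bigl(\dot PP^{-1}-y(x)+\Ad P\,y(x)\bigr)+\Ad P\,\bigl(y(x')-y(x)\bigr).$$
The last term is $O(d(x,x')^{3/4})$. Let $\epsilon$ be the parameter along the path of Fuchsian groups. The first bracket on the right is the logarithmic derivative of $e^{-\epsilon y(x)}P_\epsilon\,e^{\epsilon y(x)}$. This is a product integral of the same form as $P$, in which the derivative of $X_\ell$ is replaced by
$$\dot X_\ell-[y(x),X_\ell]=[y(x_\ell)-y(x),X_\ell],\qquad x_\ell=\ell\cap[x,x'].$$
This too is $O(d(x,x')^{3/4})$. The measure of $[x,x']$ is locally bounded, so the claim follows.

Thus $s^0$ extends continuously across $\tilde\lambda$. By~\eqref{eq:ds0}, its derivative off $\tilde\lambda$ is locally $O(\delta^{-1/4})$. Together with the H\"older bound, this shows that its mollification at scale $\epsilon$ has derivative $O(\max(\epsilon,\delta)^{-1/4})$. The complement of $\lambda$ has finitely many components and finitely many spikes, so the $\epsilon$-neighbourhood of $\lambda$ has area $O(\epsilon\log(1/\epsilon))$. Hence $\delta^{-1/2}$ is integrable, and $s^0$ is locally $H^1$.

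In the cusps $dy=A_a$, which decays exponentially. So $s^0$ is a boundary function. Since $dy$ takes values in $\mathfrak{sl}(2,\RR)$, equation~\eqref{eq:ds0} shows that $\alpha'$ is tangent and $\alpha''$ is normal to $\Sigma$ almost everywhere. Proposition~\ref{prop:boundary} gives $\|u\|=0$, and so $u=0$ by Lemma~\ref{lem:norm}.
\end{proof}

\begin{corollary}\label{cor:open}
The map $\beta:\D^*\to ML(\Sigma)$ is a local homeomorphism. In particular, groups with rational bending measure are dense in $\D^*$.
\end{corollary}
\begin{proof}
Consider the equation
\begin{equation}\label{eq:implicit}
r(G')=\Phi(m',\lambda')
\end{equation}
in the unknowns $(G',m')$, with parameter $\lambda'$. Its linearisation at $(G,m,\lambda)$ is $(u,a')\mapsto dr(u)-Ja'$. This is injective by Proposition~\ref{prop:rigid}, and hence invertible by a count of dimensions. By Lemma~\ref{lem:J} the linearisation is jointly continuous in all the variables. So for $\lambda'$ near $\lambda$ there is at most one solution in a fixed neighbourhood of $(G,m)$. Since $m$ and $\beta$ are continuous, $\beta$ is injective near $G$. Now apply invariance of domain.
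\end{proof}

The density of rational rays in the Maskit embedding was conjectured in~\cite{Se}. For geometrically finite groups, density also follows from Dular's theorem~\cite{Du2}.

\section{Positivity}\label{sec:positive}

\begin{proposition}\label{prop:rational}
The inequality of Theorem~\ref{thm:A} holds if the bending measure of $G$ is rational.
\end{proposition}
\begin{proof}
Let $a=a(u)$ and $b=b(u)$. As in the last section, define $w_a,w_b\in X_\ell^\perp$ along each leaf $\ell$ by
$$[y_a+w_a,X_\ell]=\dot X^a_\ell,\qquad[y_b+w_b,X_\ell]=\dot X^b_\ell .$$
They are now smooth sections over finitely many closed geodesics. In~\eqref{eq:s0} we take
$$y=y_a+\eta+iy_b,$$
where $\eta$ is a compactly supported real section, smooth up to the boundary of each component of $\Sigma\setminus\lambda$, whose boundary values will be chosen.

Fix a leaf with bending angle $\theta$. We have $\theta<\pi$, since $\tilde C$ has interior. Label its sides $1$ and $2$, with $e^\perp$ pointing from $1$ to $2$. Write $X=X_\ell$, $P=\exp(-i\theta X)$ and $T=\tan(\theta/2)$. On $X^\perp$ we have
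$$\ad X=-ie\times(\cdot),\qquad(\ad X)^2=1,\qquad \Ad P=\cos\theta-i\sin\theta\,\ad X.$$
Prescribe the boundary values
$$\eta_1=w_a-T[X,w_b],\qquad\eta_2=w_a+T[X,w_b].$$

We check that $s^0$ is continuous. Put $Y=y_a+w_a+i(y_b+w_b)$. The jump of $K_a+iK_b$ across $\ell$ is $\Ad B_1(Y-\Ad P\,Y)$, where $B_1$ is the value of $B$ on side $1$. Hence the jump of $s^0$ is $\Ad B_1$ applied to
$$\Ad P\,\bigl(T[X,w_b]-iw_b\bigr)+\bigl(T[X,w_b]+iw_b\bigr).$$
This vanishes, because $\cos\theta+T\sin\theta=1$ and $\sin\theta-T\cos\theta=T$. So $s^0$ is a boundary function.

Identify each flat piece with its preimage in $\HH^2$ by means of $B$. Then $\alpha'$ is the tangential part of $A_a+D\eta$, and the tangential part of $\alpha''$ is $A_b$. So Proposition~\ref{prop:boundary} applies. Using Stokes' theorem on each flat piece, we find
\begin{equation}\label{eq:edges}
\|u\|^2\leq\int_{\Sigma\setminus\lambda}(A_a+D\eta)\wedge A_b=\varpi(a,b)+\sum_\ell\int_\ell(\eta_2-\eta_1)\cdot A_be ,
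\end{equation}
where the sum is over the closed leaves in $\Sigma$.

To evaluate a term of this sum, write $w_b=p_1e^\perp+ip_2n$, with $p_1,p_2$ real functions of arc length. By~\eqref{eq:D},
$$D_ew_b=(p_1'-p_2)e^\perp+i(p_2'-p_1)n,\qquad[X,w_b]=-p_2e^\perp-ip_1n .$$
The bracket $[y_b+w_b,X]$ is constant along $\ell$, so $A_be+D_ew_b$ is a multiple of $e$. Since $A_be$ is tangent to $\HH^2$, this gives $p_2'=p_1$ and $A_be\cdot e^\perp=p_2-p_1'$. Integrating by parts round the closed leaf,
$$\int_\ell(\eta_2-\eta_1)\cdot A_be=-2T\int_\ell p_2(p_2-p_1')=-2T\int_\ell(p_1^2+p_2^2).$$
Substituting in~\eqref{eq:edges}, we obtain slightly more than was claimed:
\[
\varpi(a,b)\ \geq\ \|u\|^2+2\sum_\ell\tan\frac{\theta_\ell}2\int_\ell|w_b|^2 .\qedhere
\]
\end{proof}

\noindent{\sc Proof of Theorem~\ref{thm:A}.}
By Corollary~\ref{cor:open}, any $(G,u)$ is a limit of pairs $(G_j,u_j)$ for which $\beta(G_j)$ is rational. Apply Proposition~\ref{prop:rational} to these. The left side of the inequality converges by Lemma~\ref{lem:J}, and the right side is lower semicontinuous by Lemma~\ref{lem:norm}.\qed

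\medskip
\noindent{\sc Proof of Theorem~\ref{thm:B}.}
By Theorem~\ref{thm:A} and Lemma~\ref{lem:norm}, the linear maps $a$ and $b$ are injective, and hence are isomorphisms. The tangent map of $m$ is $a$, which is linear and varies continuously. So $m$ is a local $C^1$-diffeomorphism. If $T\beta(u)=T\beta(u')$ then $b(u)=b(u')$, so $u=u'$. The remaining assertion is Corollary~\ref{cor:open}.\qed

\section{Pleating rays}\label{sec:rays}

\noindent{\sc Proof of Theorem~\ref{thm:C}.}
Let $G\in\P$, and choose a maximal lamination carrying all the $\nu_i$. By (B1), $\Phi(m',\sum\theta_i\nu_i)$ is real analytic in $(m',\theta)$. We saw that the linearisation of~\eqref{eq:implicit} is invertible, so this equation has a real analytic local solution $(G(\theta),m(\theta))$. By Corollary~\ref{cor:open} there is a group near $G$ whose bending measure is $\sum\theta_i\nu_i$, and by uniqueness it is $G(\theta)$. Thus $\theta\mapsto G(\theta)$ parameterises a neighbourhood of $G$ in $\P$ homeomorphically.

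For $u=\sum x_j\,\dd G/\dd\theta_j$ we have $b(u)=\sum x_j\tw(\nu_j)$. By (B1) this is non-zero if $x\neq0$, so the parameterisation is an immersion. By~\eqref{eq:dual} and Theorem~\ref{thm:A},
$$-\sum_{i,j}x_ix_j\frac{\dd l_i}{\dd\theta_j}=\varpi\bigl(a(u),b(u)\bigr)\geq\|u\|^2 .$$
In particular the matrix $(\dd l_i/\dd\theta_j)$ is invertible. The complex lengths of the $\nu_i$ are holomorphic near $G$ and restrict to the $l_i$ on $\P$. Hence their differentials are independent over $\CC$, and so are the vectors $\dd G/\dd\theta_j$. The latter statement says that $\P$ is totally real. This proves (i) and (ii).

On a ray, $u=dG/d\theta$ satisfies $\|u\|^2\leq-dl/d\theta$. The first assertion of (iii) follows by the Cauchy--Schwarz inequality.

For the second, let $\omega$ be any closed form representing $u$ on $C$. Use coordinates on the tube in which the metric is $d\varrho^2+\sinh^2\varrho\,d\phi^2+\cosh^2\varrho\,dx^2$. The unit translation $X$ along the axis is a flat section of $E$ over the tube, with $|X|^2=\cosh2\varrho$. The scalar form $X\cdot\omega$ is closed, and its period round the core is $dL(u)$. So for almost every $\varrho<R$,
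$$2\pi\,dL(u)=\int_0^{2\pi}\!\!\int_0^{\Re L}X\cdot\omega(\dd/\dd x)\,dx\,d\phi .$$
By the Cauchy--Schwarz inequality,
$$2\pi|dL(u)|^2\leq\Re L\,\cosh2\varrho\,\cosh^2\varrho\iint|\omega|^2\,dx\,d\phi .$$
Multiply by $\tanh\varrho/\cosh2\varrho$ and integrate over $0<\varrho<R$. This gives
$$\pi\log(1+\tanh^2R)\,|dL(u)|^2\leq\Re L\int_C|\omega|^2 .$$
Taking the infimum over $\omega$ and using $\|u\|^2\leq-dl/d\theta$ completes the proof.\qed

\medskip
Equation~\eqref{eq:implicit} involves only representations. The proof shows that a pleating ray, rational or not, can always be continued locally by solving this non-singular analytic system, with no separate test for discreteness.

\section*{Appendix}

We verify~\eqref{eq:D} and \eqref{eq:ax}--\eqref{eq:gaff}.

If $K$ is a Killing field and $W=\frac12\curl K$, then $\nabla_XK=W\times X$. The identity $\nabla_X(\nabla K)=R(X,K)$ gives $\nabla_XW=X\times K$ in curvature $-1$. These two equations say that $K+iW$ is parallel for the connection~\eqref{eq:D}.

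For a vector $Z$ let $S_Z$ be the endomorphism $X\mapsto X\times Z$, so that $Ds=\nabla s-iS_s$. For any endomorphism $A$,
$$\tr S_Z=0,\qquad\ax S_Z=-2Z,\qquad\tr(AS_Z)=Z\cdot\ax A .$$
The first two identities in~\eqref{eq:ax} follow at once. The third follows because a closed form is locally $Ds$, and $\dv\curl=0$.

Put $\kappa(A,A')=\tr A\tr A'-\tr(AA')$, so that $q(\omega,\eta)=-\Re\kappa(\omega,\bar\eta)$. Expanding in a frame gives $\hat A\wedge A'=\kappa(A,A')\,\mathrm{vol}$. A form $\omega$ is closed if and only if $d^\nabla\omega=i\hat\omega$, that is, $d^\nabla\omega'=-\widehat{\omega''}$ and $d^\nabla\omega''=\widehat{\omega'}$. In this case
$$d(\omega'\wedge\omega'')=-\bigl(\kappa(\omega'',\omega'')+\kappa(\omega',\omega')\bigr)\mathrm{vol}=q(\omega,\omega)\,\mathrm{vol}.$$
Also
$$d^\nabla\hat\omega(e_1,e_2,e_3)=-i\sum\epsilon_{jkl}\,e_j\times(e_k\times\omega e_l)=-i\ax\omega ,$$
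while $\kappa(\omega,\nabla\bar s)=\kappa(\omega,\overline{Ds})+i\bar s\cdot\ax\omega$. Adding, we get $d(\hat\omega\cdot\bar s)=\kappa(\omega,\overline{Ds})\,\mathrm{vol}$. This proves~\eqref{eq:stokes}.

Finally, the real and imaginary parts of $Ds$ are $\nabla V+S_W$ and $\nabla W-S_V$. Hence
\begin{align*}
q(Ds,Ds)={}&-\kappa(\nabla V,\nabla V)-2|V|^2-\kappa(\nabla W,\nabla W)-2|W|^2\\
&+2W\cdot\curl V-2V\cdot\curl W .
\end{align*}
Since the Ricci curvature is $-2$, we have $\dv(\nabla_VV-V\dv V)=-\kappa(\nabla V,\nabla V)-2|V|^2$, and similarly for $W$. The last two terms are $2\dv(V\times W)$. This proves~\eqref{eq:gaff}.

\end{document}
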